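\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb,amsfonts}
\title{{\bf On integral points of log Calabi-Yau varieties over function fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\beginproof}{\emph{Proof:} }
\newcommand{\qed}{\hfill $\Box$\smallskip}

\begin{document}
\maketitle

\begin{abstract}
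Let $D$ be a log canonical anticanonical divisor in a smooth rationally connected projective variety $X$ of dimension $n$, such as a smooth hypersurface of degree $n+1$ in $\bP^n$. Does $X\setminus D$ have as many integral points over function fields as Campana's conjectures predict? We show that it does: $X\setminus D$ is geometrically special. The main step is to prove that two general points of $X\setminus D$ are joined by a chain of $n$ images of $\Gm$. We also prove potential density of integral points when $D$ moves in a pencil, and in certain families of degree up to $n$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Two general points of a Fano manifold can be joined by a rational curve \cite{C1,KMM}. Such curves move freely, and this is the source of most of what is known about points of Fano varieties over function fields. For an open variety $U=X\setminus D$, the same role is played by affine lines when $K_X+D$ is negative \cite{CZ}. This paper concerns the borderline case $K_X+D=0$, with $(X,D)$ log canonical. Then no affine line passes through a very general point of $U$, and the simplest curves available are the nonconstant morphisms $\Gm\to U$, which we call \emph{$\Gm$-curves}. Keel and McKernan showed that there is one through a general point if $X$ is smooth and uniruled \cite[\S 5]{KM}. However, such a curve cannot move once a very general point on it is fixed. Moreover, smoothing two of them which meet in $U$ gives a curve with four punctures, so the usual ways of producing curves in new directions do not apply.

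Campana's conjectures nevertheless predict that $U$ has many integral points, since varieties of logarithmic Kodaira dimension zero are special \cite{C2}. Javanpeykar and Rousseau made the prediction precise over function fields \cite{JR}; see also \cite{BJL}. They call a variety $U$ \emph{geometrically special} if, for a Zariski dense set of points $x\in U$, there is a smooth pointed curve $(C,c)$ such that the graphs of the morphisms $(C,c)\to(U,x)$ are Zariski dense in $C\times U$. They conjectured that special varieties have this property. It has been verified for rationally connected projective varieties and abelian varieties \cite{JR}, for some symmetric powers \cite{BJL}, and for algebraic groups, elliptic K3 surfaces and Enriques surfaces \cite{B}. In these cases the morphisms come from complete rational curves or from a group law.

For nonconstant families, Hassett and Tschinkel proved potential density of integral points on a large class of log Fano pairs \cite{HT2}. They also proved density of sections for very general pencils of K3 surfaces of low degree, and Coskun and Starr extended this to very general pencils of Calabi-Yau hypersurfaces \cite{HT3}. For complements of smooth anticanonical divisors, the general density theorems that we know of concern surfaces \cite{HT1,Co}.

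We settle the conjecture for complements of anticanonical divisors in rationally connected manifolds. Let $X$ be smooth, projective and rationally connected of dimension $n$, and let $D\in\vert-K_X\vert$ be log canonical, for example smooth or with normal crossings. We show that two general points of $U=X\setminus D$ are joined by a chain of $n$ $\Gm$-curves (Theorem \ref{th:chains}). We then show that $U$ is geometrically special, with $C$ the complement of $2n$ points in $\bP^1$, and that it remains so after a closed subset of codimension two is removed (Theorem \ref{th:special}). The last statement is a case of the puncturing conjecture of \cite{BJL}. Finally, we prove potential density of integral points over $\bC(t)$ when $D$ is replaced by a moving divisor $s_0+ts_1+\cdots+t^{\lambda}s_{\lambda}=0$ whose coefficients have algebraically independent ratios (Theorem \ref{th:moving}). This covers every pencil with log canonical general member. To our knowledge these results are new in this generality, already for Fano manifolds with smooth $D$.

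In section \ref{sec:def}, we study rational curves whose contact orders with $D$ are fixed and whose contact points move. The tool is the residue expansion of the volume form of $U$ on such a family. Voisin used the volume form of an anticanonical divisor in a related way to construct $K$-correspondences \cite{V}, and Keel and Yu use that of $U$ to control degenerations of curves in \cite{KY}.

In section \ref{sec:collisions}, we let the contact points collide. Suppose that a covector at a very general point kills all $\Gm$-curves, and take a minimal family of rational curves which it does not kill. Its value on the tangent vector is an algebraic function of degree one in the contact points. We show that this function is divisible by the product of their differences, which is impossible if there are three or more of them.

In section \ref{sec:main}, we deduce the density theorems from a criterion whose proof occupies section \ref{sec:smoothing}.

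We do not treat singular $X$, and our arguments use the uncountability of the ground field.

\smallskip

\noindent{\bf Notation and Conventions}

All varieties are over $\bC$, and dense means Zariski dense. A property holds at a very general point if it holds outside a countable union of proper closed subsets. We fix a smooth projective variety $X\subset\bP^N$ of dimension $n\ge1$ and write $K=\bC(X)$. We denote by $D\in\vert-K_X\vert$ a divisor such that $(X,D)$ is log canonical, by $U$ its complement, and by $\omega$ a rational $n$-form with divisor $-D$. A log resolution $(Y,\Delta)$ of $(X,D)$ is projective and is an isomorphism over $U$, and $\Delta$ is the reduced preimage of $D$. We abbreviate simple normal crossing to snc. The coordinate on $\bP^1$ is $z$, and $\zeta=1/z$.

\section{Deforming rational curves with moving contact points}
\label{sec:def}

This section sets up the spaces of rational curves that we need and computes the pullback of $\omega$ to them. It follows from the computation that no bubble can form at a marked point with general image, as long as the contact points stay away from it. We do not yet assume that $X$ is rationally connected.

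\subsection{Review of logarithmic forms}

A rational $p$-form on a variety is \emph{logarithmic} if it is a global section of $\Omega^p_Z(\log G)$ for some smooth projective model $Z$ and some snc divisor $G\subset Z$. Forms with logarithmic poles are preserved by pullback under morphisms of snc pairs \cite[Ch.~11]{I}. Together with resolution of singularities and the residue sequence, this gives the following standard facts.
\begin{enumerate}
\item The pullback of a logarithmic form by a dominant rational map is logarithmic.
\item If $E$ is a prime divisor on any smooth model, then a logarithmic $p$-form is a section of $\Omega^p(\log E)$ near a general point of $E$.
\item Its residue is a logarithmic form on $E$, and is closed if the original form is.
\end{enumerate}
The hypothesis that $(X,D)$ is log canonical says exactly that $\omega$ is logarithmic.

\subsection{Families with prescribed contact orders}

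\begin{definition}
\label{th:family}
Fix integers $h>0$, $k\ge0$ and $m_1,\ldots,m_k>0$. Consider the locus in $\Hom(\bP^1,X)\times\bA^k$ of tuples $(f,w_1,\ldots,w_k)$ such that $f$ has degree $h$ in $\bP^N$, $f(0)\in U$, the $w_j$ are distinct, and
\begin{equation}
\label{eq:contact}
f^*D=\sum_{j=1}^k m_j\,[\zeta=w_j].
\end{equation}
A \emph{family of type $(h,k)$} is an irreducible component $B$ of such a locus, with its reduced structure. We write $x=f(0)$ and $v=f'(0)$, so that $x:B\to U$ is a morphism and $v$ is a section of $x^*T_U$. The family is \emph{dominant} if $x$ is dominant.
\end{definition}

There are countably many families, so a family containing a map with $f(0)$ very general is dominant. The group of affine transformations of $\zeta$ is connected, and hence acts on each family. In particular, replacing $f(z)$ by $f(\mu z)$ fixes $x$ and multiplies $v$ and each $w_j$ by $\mu$.

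Every family of type $(h,k)$ satisfies
\begin{equation}
\label{eq:dim}
\dim B\ge n+k.
\end{equation}
Indeed, put $d=\sum m_j=-K_X\cdot f_*[\bP^1]$. Every component of $\Hom(\bP^1,X)$ through $f$ has dimension at least $n+d$ \cite[II.1.2]{K}. Both sides of equation \ref{eq:contact} define morphisms to $\Sym^d(\bP^1\setminus 0)=\bA^d$, so their equality imposes $d$ equations.

For the rest of this section, $B$ is a dominant family, which we replace by a smooth dense open subset when convenient. Let $F:B\times\bP^1\to X$ be the evaluation map and let $\Gamma_j\cong B$ be the section $\zeta=w_j$. We regard the contraction $\iota_v\omega$ as an $(n-1)$-form on $B$ by pulling back along $x$.

\begin{lemma}
\label{th:residues}
There are closed logarithmic $(n-1)$-forms $\rho_1,\ldots,\rho_k$ on $B$ such that $\sum\rho_j=0$ and
\begin{align}
F^*\omega&=x^*\omega+\sum_{j=1}^k d\log(1-w_jz)\wedge\rho_j, \label{eq:form}\\
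\iota_v\omega&=-\sum_{j=1}^k w_j\rho_j. \label{eq:velocity}
\end{align}
\end{lemma}

\beginproof The form $F^*\omega$ is closed and logarithmic, and it is regular away from the disjoint sections $\Gamma_j$. Let $\rho_j$ be its residue along $\Gamma_j$, so that $F^*\omega-d\log(\zeta-w_j)\wedge\rho_j$ is regular along $\Gamma_j$. Then $\rho_j$ is closed and logarithmic. Applying the residue theorem on the fibers $\bP^1$ to the component of $F^*\omega$ in $\Omega^{n-1}_B\boxtimes\Omega^1_{\bP^1}$ gives $\sum\rho_j=0$.

It follows that the sum in equation \ref{eq:form} equals $\sum d\log(\zeta-w_j)\wedge\rho_j$, and that it differs from $F^*\omega$ by a regular form on $B\times\bP^1$. Such a form is pulled back from $B$, and restriction to $z=0$ shows that it is $x^*\omega$. Equation \ref{eq:velocity} follows by contracting with $\partial/\partial z$ and restricting to $z=0$.\qed

In particular, $v=0$ if $k\le1$.

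\subsection{Limits of curves through a general point}
\label{sec:limits}

Let $E$ be a prime divisor on a smooth variety $B'$ birational to $B$. We call $E$ \emph{admissible} if $x:B'\dashrightarrow U$ and the functions $w_j$ are regular at its generic point, and $E$ dominates $U$. The $w_j$ may coincide along $E$, and the curves may degenerate there.

Let $e$ be a general point of an admissible divisor $E$. Choose analytic coordinates on $U$ near $x(e)$ in which $\omega=dx_1\wedge\cdots\wedge dx_n$. Since $E\to U$ is smooth at $e$, they extend to coordinates $(x_1,\ldots,x_n,u_1,\ldots,u_m)$ on $B'$ with $E=\{u_1=0\}$. As $\rho_j$ is logarithmic, we can write
\begin{equation}
\label{eq:xi}
\rho_j\equiv\iota_{\xi_j}\omega \pmod{du_1/u_1,\,du_2,\ldots,du_m},
\end{equation}
where $\xi_j=\sum_i\xi_{ji}(x,u)\,\partial/\partial x_i$ has coefficients which are holomorphic near $e$, \emph{including along $E$}.

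\begin{lemma}
\label{th:no_bubble}
The rational map $F:B'\times\bP^1\dashrightarrow X$ is regular at $(e,0)$.
\end{lemma}

\beginproof Near $(e,0)$ we have holomorphic vector fields
$$\eta=\sum_{j=1}^k\frac{w_j}{1-w_jz}\,\xi_j,\qquad \theta=\frac{\partial}{\partial z}+\eta.$$
They are tangent to the slices on which $u_1,\ldots,u_m$ are constant. By equations \ref{eq:form} and \ref{eq:xi}, the restriction of $F^*\omega$ to a slice with $u_1\ne0$ is $\omega-dz\wedge\iota_{\eta}\omega$. This form vanishes nowhere, and its contraction with $\theta$ is zero. Hence $F$ is a submersion on the slice and $dF(\theta)=0$.

Let $p$ send a point near $(e,0)$ to the point of $B'$ where its trajectory under $\theta$ meets $z=0$. Then $p$ is holomorphic, and we have shown that $F=x\circ p$ where $u_1\neq0$. So $F$ extends holomorphically over $(e,0)$, and is therefore regular there.\qed

We now play the lower bound \ref{eq:dim} against an upper bound, as is done for plane curves with contact conditions in \cite{CH} and \cite[Theorem 2.6]{Cad}. Statements 1 and 3 below can also be obtained by deformation theory; compare \cite[\S 3]{KY}. Let $L=\bC(B)$, viewed as an extension of $K$ through $x$, and let $R$ be the integral closure of $K[w]=K[w_1,\ldots,w_k]$ in $L$.

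\begin{proposition}
\label{th:finite}
Let $B$ be a dominant family of type $(h,k)$.
\begin{enumerate}
\item The morphism $(x,w):B\to U\times\bA^k$ is dominant and generically finite.
\item If $P$ is a rational section of $\Sym^r\Omega^1_X$, then $P(v)\in R$.
\item If $Z\subset U$ is closed of codimension at least $2$, then a general member of $B$ does not meet $Z$.
\end{enumerate}
\end{proposition}

\beginproof Fix a dense affine open subset of $U$. For each regular function $\varphi$ on it, the Taylor coefficients of $\varphi\circ F$ at $z=0$ are elements of $L$. By Lemma \ref{th:no_bubble}, they have no poles along admissible divisors. Choose a normal $K$-variety $V$ with function field $L$ on which $w$ defines a proper morphism $V\to\bA^k_K$. Each prime divisor of $V$ spreads out to an admissible divisor. So the Taylor coefficients lie in $H^0(V,\sO_V)$, which is finite over $K[w]$. The coefficients of $z$ give statement 2.

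A map $f$ is determined by its Taylor series, so $L$ is algebraic over the field generated by $w$ and these coefficients. It is therefore algebraic over $K(w)$. Inequality \ref{eq:dim} now forces the $w_j$ to be algebraically independent over $K$, which proves statement 1.

Shrink $B$ so that $(x,w)$ is \'etale. On a submanifold of $(B\times\bP^1)\setminus\bigcup\Gamma_j$ where $w$ and $z$ are constant, equation \ref{eq:form} restricts to $F^*\omega=x^*\omega$. (For $z=\infty$, write the sum in terms of $\zeta$.) Thus $F$ is smooth away from the $\Gamma_j$. So $F^{-1}(Z)$ has codimension at least $2$ in $B\times\bP^1$ and does not dominate $B$.\qed

\section{Collisions of contact points}
\label{sec:collisions}

In this section we show that an equation of low degree which holds for the tangent vectors of $\Gm$-curves holds for those of all rational curves through a very general point. We keep the notation of section \ref{sec:limits}.

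The ring $R$ may be ramified over $w_i=w_j$, so an element of $R$ which vanishes there could vanish like a fractional power of $w_i-w_j$. The key point is that this does not happen for functions of the tangent vector.

\begin{lemma}
\label{th:order}
Let $B$ be a dominant family, let $P$ be a rational section of $\Sym^r\Omega^1_X$, and let $s=P(v)\in R$. If a height one prime $\mathfrak{p}\subset R$ contains both $s$ and $w_i-w_j$, where $i\neq j$, then
$$\ord_{\mathfrak{p}}(s)\ge\ord_{\mathfrak{p}}(w_i-w_j).$$
\end{lemma}

\beginproof We may take $(i,j)=(1,2)$. By going down, $\mathfrak{p}$ lies over the prime $(w_1-w_2)$ of $K[w]$. So it corresponds to an admissible divisor $E$, on the smooth locus of the normalization of $U\times\bA^k$ in $L$, which dominates $U\times\{w_1=w_2\}$. Let $a=\ord_{\mathfrak{p}}(w_1-w_2)$. Near a general point of $E$ there are analytic coordinates
$$(x_1,\ldots,x_n,u,w_2,\ldots,w_k),\qquad w_1=w_2+u^a.$$
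Use these in equation \ref{eq:xi}. Away from $E$, the functions $(x,w)$ are also local coordinates, and $\rho_j\equiv\iota_{\xi_j}\omega$ modulo $dw_1,\ldots,dw_k$.

Since the $\rho_j$ are closed, equation \ref{eq:velocity} gives
$$d(\iota_v\omega)=-\sum_{j=1}^k dw_j\wedge\rho_j.$$
Comparing the terms made of $dw_1$ and $n-1$ of the $dx_i$, we obtain $\partial v/\partial w_1=-\xi_1$. Therefore
$$\frac{\partial v}{\partial u}=-a\,u^{a-1}\xi_1.$$
As $\xi_1$ is holomorphic along $E$, the difference $v-v\vert_{u=0}$ is divisible by $u^a$. The coefficients of $P$ depend only on $x$ and are holomorphic at our general point, so $s-s\vert_{u=0}$ is also divisible by $u^a$. By hypothesis $s\vert_{u=0}=0$.\qed

\begin{proposition}
\label{th:propagation}
Let $P$ be a rational section of $\Sym^r\Omega^1_X$, where $r\ge1$. If $P(v)=0$ on every dominant family of type $(h,k)$ with $\binom{k}{2}\le r$, then $P(v)=0$ on every dominant family.
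\end{proposition}

\beginproof Suppose not, and choose a dominant family $B$ with $s=P(v)\neq0$ whose type $(h,k)$ is smallest in the lexicographic order. Then $\binom{k}{2}>r$.

We first show that $s$ lies in every height one prime of $R$ containing some $w_i-w_j$ with $i\ne j$. Let $E$ be the corresponding admissible divisor. Over the discrete valuation ring of $E$, the map $F$ is given by $N+1$ binary forms of degree $h$ whose coefficients do not all vanish on $E$. Reducing these forms and removing their common factor gives maps $f_e:\bP^1\to X$ of degree at most $h$, for $e\in E$ very general. By Lemma \ref{th:no_bubble}, we have $f_e(0)=x(e)$ and $f_e'(0)=v(e)$.

If $f_e$ is constant, then $s(e)=0$. Otherwise, after ordering its contact points, $f_e$ belongs to a family of some type $(h',k')$, which is dominant because $x(e)$ is very general. If $h'=h$, then there was no common factor and $F$ is regular along $\{e\}\times\bP^1$. In that case $f_e^*D=\sum m_j[\zeta=w_j(e)]$, and so $k'<k$. Thus $(h',k')<(h,k)$ in every case, and $s(e)=0$ by minimality.

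The ring $R$ is a normal Noetherian domain, and a height one prime contains at most one of the differences $w_i-w_j$ with $i<j$. Lemma \ref{th:order} therefore shows that
$$s\in\Big(\prod_{i<j}(w_i-w_j)\Big)R.$$
Let $\delta=[L:K(w)]$. The norm of $s$ is a nonzero element of $K[w]$ divisible by $\prod_{i<j}(w_i-w_j)^{\delta}$. Rescaling $z$ acts on $L$ by $K$-automorphisms which multiply $w$ by $\mu$ and $s$ by $\mu^r$, so this norm is homogeneous of degree $r\delta$. Hence $\binom{k}{2}\le r$, a contradiction.\qed

Fix a log resolution $(Y,\Delta)$ of $(X,D)$.

\begin{definition}
\label{th:chain_def}
A $\Gm$-curve $\gamma:\Gm\to Y\setminus\Delta$ is \emph{free} if it extends to a morphism $\bP^1\to Y$ under which $T_Y(-\log\Delta)$ pulls back to a trivial bundle. A \emph{free chain of length $\ell$ from $x$ to $y$} consists of free $\Gm$-curves $\gamma_1,\ldots,\gamma_{\ell}$ and numbers $\tau_1,\ldots,\tau_{\ell}\in\Gm\setminus\{1\}$ such that $\gamma_1(1)=x$, $\gamma_i(\tau_i)=\gamma_{i+1}(1)$ for $i<\ell$, and $\gamma_{\ell}(\tau_{\ell})=y$.
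\end{definition}

We can now prove that $U$ is connected by $\Gm$-curves.

\begin{theorem}
\label{th:chains}
If $X$ is rationally connected, then there is a dense open subset $U_0\subset U$ such that the following hold for every $x\in U_0$.
\begin{enumerate}
\item No nonzero quadratic form on $T_xU$ vanishes on the tangent vectors $\gamma'(1)$ of all the free $\Gm$-curves with $\gamma(1)=x$. In particular, these vectors span $T_xU$.
\item The endpoints of the free chains of length $n$ from $x$ contain a dense open subset of $U$.
\end{enumerate}
\end{theorem}

\beginproof Since $X$ is rationally connected, there is a map $f:\bP^1\to X$ with $f^*T_X$ ample \cite[IV.3.7]{K}. Then $H^1(f^*T_X(-2))=0$, so the morphism from $\Hom(\bP^1,X)$ to the total space of $T_X$ given by the derivative at $0$ is smooth at $f$. Thus a very general tangent vector of $X$ is the vector $v$ of a member of a dominant family. By Proposition \ref{th:propagation} with $r=2$, no nonzero rational section of $\Sym^2\Omega^1_X$ vanishes on $v$ for all dominant families with $k=2$. These sections form a finite dimensional $K$-vector space, so finitely many such families already have this property.

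The affine group acts simply transitively on pairs $w_1\neq w_2$, so we lose nothing by fixing $(w_1,w_2)$ in each of these families. Let $S$ be the disjoint union of the resulting varieties, each of which is generically finite over $U$ by Proposition \ref{th:finite}. Change the coordinate on $\bP^1$ so that the contact points are $0,\infty$ and the marked point is $1$. We get $\gamma:S\times\Gm\to U$. After restricting to a suitable dense open subset $U_0\subset U$, we may assume that
\begin{itemize}
\item $q=\gamma(\cdot,1):S\to U_0$ is finite \'etale,
\item evaluation on $\gamma'(1)$ gives a map $\Sym^2\Omega^1_{U_0}\to q_*\sO_S$ which is injective on every fiber, and
\item $\gamma$ extends to a morphism $S\times\bP^1\to Y$.
\end{itemize}
The last is possible because the indeterminacy locus has codimension at least $2$, and so does not dominate a component of $S$.

To prove statement 1, it remains to check that these curves are free. The preimage of $\Delta$ is $S\times\{0,\infty\}$. So a local equation of a component of $\Delta$ pulls back to a unit times a power of $z$ or $\zeta$, and the derivatives of $\gamma$ along $S$ are sections of $\gamma^*T_Y(-\log\Delta)$. For each point of $S$ we obtain $n$ sections over $\bP^1$ which are independent at $1$. Evaluating $\omega\in H^0(Y,K_Y+\Delta)$ on them gives a regular function on $\bP^1$ which is nonzero at $1$. It is constant, so the sections are a basis everywhere.

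For statement 2, choose $p_1,\ldots,p_n\in q^{-1}(x)$ whose curves have independent tangent vectors. Let $y\mapsto p_i(y)$ be the local analytic inverse of $q$ through $p_i$, and put $\phi_i^{\tau}(y)=\gamma(p_i(y),\tau)$. The map
$$(\tau_1,\ldots,\tau_n)\mapsto\phi_n^{\tau_n}\circ\cdots\circ\phi_1^{\tau_1}(x)$$
is defined near $(1,\ldots,1)$ and has invertible differential there. So the endpoints of chains of length $n$ made from members of $S$ contain a nonempty analytic open set. They also form a constructible set, and the statement follows.\qed

\noindent{\bf Remark} Log canonicity cannot be omitted. If $D\subset\bP^2$ consists of three concurrent lines, then $U\cong\bA^1\times(\bP^1\setminus\{0,1,\infty\})$, and every $\Gm$-curve lies in a fiber of the second projection.

\section{Derivation of the density theorems}
\label{sec:main}

The following criterion turns chains in one fiber into sections. Its proof is postponed to section \ref{sec:smoothing}.

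Let $\sY$ be a quasi-projective variety, let $\pi:\sY\to\bP^1$ be a smooth morphism with irreducible fibers, and let $\Delta\subset\sY$ be a relative snc divisor. Write $\sT=T_{\sY/\bP^1}(-\log\Delta)$. Free chains in a fiber $(\sY_b,\Delta_b)$ are defined as in Definition \ref{th:chain_def}.

\begin{proposition}
\label{th:criterion}
Let $\sigma$ be a section of $\pi$ not contained in $\Delta$, let $S_0=\sigma^{-1}(\Delta)$, and let $A\subset\bP^1\setminus S_0$ be a finite set. Assume that
\begin{enumerate}
\item $H^1(\bP^1,\sigma^*\sT(-A))=0$, and
\item for some $b\notin S_0\cup A$, the endpoints of the free chains of length $\ell$ from $\sigma(b)$ are dense in $\sY_b$.
\end{enumerate}
Then for a very general set $S_1\subset\bP^1$ of $2\ell$ points, the sections which agree with $\sigma$ on $A$ and meet $\Delta$ only over $S_0\cup S_1$ have dense union in $\sY$.
\end{proposition}

We apply this first to a constant family.

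\begin{theorem}
\label{th:special}
Let $X$ be a smooth rationally connected projective variety of dimension $n$, let $D\in\vert-K_X\vert$ be log canonical, and let $U=X\setminus D$.
\begin{enumerate}
\item Let $x\in U$ be a general point, and then let $S\subset\bP^1$ be a very general set of $2n$ points. The graphs of the morphisms $f:\bP^1\setminus S\to U$ with $f(0)=x$ are dense in $\bP^1\times U$.
\item For every closed subset $Z\subset U$ of codimension at least $2$, possibly empty, $U\setminus Z$ is geometrically special.
\end{enumerate}
\end{theorem}

\beginproof Let $Y$ be a log resolution and let $x\in U_0$. Take $\sY=Y\times\bP^1$ with the constant boundary, let $\sigma$ be the constant section $x$, and take $A=\{0\}$ and $b=1$. Then $S_0$ is empty and $\sigma^*\sT(-A)\cong\sO(-1)^n$. The second hypothesis of Proposition \ref{th:criterion} holds with $\ell=n$ by Theorem \ref{th:chains}. This proves statement 1.

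For each $k$, consider the points $(x,w)\in U\times\bA^k$ which come from a member of some family meeting $Z$. They lie in a countable union of proper closed subsets. This is clear for families which are not dominant, and for the others it follows from statements 1 and 3 of Proposition \ref{th:finite}. If $x$ is very general and $S$ is then chosen very general, no ordered subset of $S$ gives such a point. A nonconstant morphism as in statement 1 extends to a map $\bP^1\to X$ whose contact points lie in $S$, so it avoids $Z$. Hence the same morphisms show that $U\setminus Z$ is geometrically special.\qed

Next we let the divisor move. Given $s_0,\ldots,s_{\lambda}\in H^0(X,-K_X)$, let $\sD\subset X\times\bP^1$ be the divisor of degree $\lambda$ in $t$ defined by
$$s_0+ts_1+\cdots+t^{\lambda}s_{\lambda}=0,$$
and let $D_t$ be its fibers. For a finite set $S\subset\bP^1$, a point of $X(\bC(t))$ is \emph{$S$-integral} if its graph meets $\sD$ only over $S$.

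\begin{theorem}
\label{th:moving}
Let $X$ be a smooth rationally connected projective variety of dimension $n$, and let $1\le\lambda\le n$. Assume that $(X,D_t)$ is log canonical for general $t$, and that $[s_0:\cdots:s_{\lambda}]:X\dashrightarrow\bP^{\lambda}$ is dominant. Then there is a set $S\subset\bP^1$ of $2n+\lambda$ points such that the $S$-integral points are dense in $X_{\bC(t)}$.
\end{theorem}

\beginproof Identify $\bP^{\lambda}$ with the space of effective divisors of degree $\lambda$ on $\bP^1$. At a general point $x\in X$, the map to $\bP^{\lambda}$ is a submersion and its value is a reduced divisor. The points of this divisor are local coordinates on $\bP^{\lambda}$. So near $\{x\}\times\bP^1$, the divisor $\sD$ is the disjoint union of the graphs of analytic functions $t_1,\ldots,t_{\lambda}$ whose differentials at $x$ are independent. In particular, $\sD$ is smooth over $\bP^1$ at these points.

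Take a log resolution of $(X\times\bP^1,\sD)$ which is an isomorphism away from the singular locus of $\sD$. Let $\Delta$ be the reduced preimage of $\sD$, and let $\sY$ be the open subset on which the projection to $\bP^1$ is smooth and $\Delta$ is a relative snc divisor. Each fiber $\sY_t$ contains $X\setminus D_t$ as a dense open subset, and so is irreducible. By generic smoothness, we can choose $b$ so that $(X,D_b)$ is log canonical and $(\sY_b,\Delta_b)$ is a log resolution of it.

Choose $x$ general as above, and in the open set given by Theorem \ref{th:chains} for this resolution. The constant section $\sigma$ through $x$ lies in $\sY$, and $S_0=\{t_1(x),\ldots,t_{\lambda}(x)\}$ does not contain $b$. The bundle $\sigma^*\sT$ is the subsheaf of $T_xX\otimes\sO_{\bP^1}$ of sections killed by $dt_j$ at the point $t_j(x)$, for each $j$. Since the $dt_j$ are independent,
$$\sigma^*\sT\cong\sO(-1)^{\lambda}\oplus\sO^{n-\lambda}.$$
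Proposition \ref{th:criterion} now applies with $A=\emptyset$ and $\ell=n$. So the graphs of the $(S_0\cup S_1)$-integral points are dense in $X\times\bP^1$, which is the assertion.\qed

For example, let $G_0$ and $G_1$ be linearly independent forms of degree $n+1$ in $n+1$ variables, one of which is nonsingular. Then there is a finite set $S\subset\bC$ such that the tuples of polynomials $x(t)$ for which $G_0(x(t))+tG_1(x(t))$ is nonzero outside $S$ are dense in $\bP^n_{\bC(t)}$.

\section{Smoothing a section with a chain attached}
\label{sec:smoothing}

It remains to prove Proposition \ref{th:criterion}. As in \cite{HT3}, we attach vertical rational curves to a section and smooth the result. The curves we attach are multiple covers $\gamma_i(z^{N_i})$ of the members of a free chain. These have only two contact points each, however large the $N_i$ are, and they play the role of the power maps in Bartsch's argument for algebraic groups \cite{B}.

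We begin with the parameter spaces. Consider $\overline{M}_{0,2\ell+4}$, with markings $a_1,a_2,a_3$, $p_1,q_1,\ldots,p_{\ell},q_{\ell}$ and $c$. Forgetting all markings but the $a_i$ gives a morphism $\kappa$ from the universal curve to $\bP^1$. We normalize it so that the $a_i$ go to three fixed points different from $b$. Let $M\subset\overline{M}_{0,2\ell+4}$ be the open subset where $\kappa$ sends no node, and none of the $p_i$ and $q_i$, into $S_0\cup A$.

Let $\Delta_1,\ldots,\Delta_r$ be the components of $\Delta$. Given nonnegative integers $m_{\alpha i}$ and $m'_{\alpha i}$, consider the $M$-scheme parametrizing a curve $C\in M$ together with a morphism $f:C\to\sY$ such that $\pi\circ f=\kappa$, $f=\sigma\circ\kappa$ on $\kappa^{-1}(A)$, and
\begin{equation}
\label{eq:prescribed}
f^*\Delta_{\alpha}=\kappa^*\sigma^*\Delta_{\alpha}+\sum_{i=1}^{\ell}(m_{\alpha i}p_i+m'_{\alpha i}q_i),\qquad 1\le\alpha\le r,
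\end{equation}
as relative Cartier divisors. It is a locally closed subscheme of the relative Hom scheme. Let $\widetilde{H}$ be the disjoint union of these schemes over all choices of the integers, and let $H\subset\widetilde{H}$ be the open subscheme where $\widetilde{H}\to M$ is smooth. It has countably many components.

We need two lemmas. The first is the usual deformation theory of maps with prescribed contact; compare \cite[\S 5]{KM}.

\begin{lemma}
\label{th:unobstructed}
A point $(C,f)\in\widetilde{H}$ with $H^1(C,f^*\sT(-\kappa^*A))=0$ lies in $H$.
\end{lemma}

\beginproof We check the infinitesimal lifting criterion for a small extension of Artin local rings over $M$. Locally on $\sY$, choose relative \'etale coordinates $y_1,\ldots,y_n$ in which the components of $\Delta$ are coordinate hyperplanes. If $y_i$ defines a component, then equation \ref{eq:prescribed} says that $f^*y_i$ is a unit times a local equation of the prescribed divisor. This divisor is defined over the larger ring. So $f$ lifts locally on $C$: we lift these units and the remaining functions $f^*y_i$, keeping the prescribed values along $\kappa^{-1}(A)$. The local lifts form a torsor under $f^*\sT(-\kappa^*A)$, and by hypothesis this torsor has a global section.\qed

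The second lemma is a variant of the density criterion of \cite[Theorem D]{BJL}.

\begin{lemma}
\label{th:leading}
Let $W$ be an irreducible variety smooth over $M$, let $\ev:H\to W$ be a morphism over $M$, and let $\Sigma\subset M$ be a smooth locally closed subvariety. If $W_{\Sigma}$ is nonempty and $\ev(H_{\Sigma})$ is dense in $W_{\Sigma}$, then $\ev(H)$ is dense in $W$.
\end{lemma}

\beginproof After shrinking $M$, $W$ and $H$, we may assume that $\Sigma$ is closed and that $W$ is affine and still meets $W_{\Sigma}$. Suppose that a nonzero function $g$ on $W$ vanishes on $\ev(H)$. Let $I$ be the ideal of $W_{\Sigma}$ and let $\mathcal{N}$ be the normal bundle of $\Sigma$ in $M$. By Krull's intersection theorem, there is a largest $a\ge0$ with $g\in I^a$. Since $W$ is flat over $M$, the class of $g$ in $I^a/I^{a+1}$ is a nonzero section $\bar{g}$ of the pullback of $\Sym^a\mathcal{N}^{\vee}$ to $W_{\Sigma}$.

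Since $H$ is also flat over $M$, the pullback of $\bar{g}$ to $H_{\Sigma}$ is the corresponding class of $\ev^*g$. But $\ev^*g=0$, because $H$ is reduced. So $\bar{g}$ vanishes on a dense subset of the smooth scheme $W_{\Sigma}$, a contradiction.\qed

We now prove Proposition \ref{th:criterion}. Let $W=M\times_{\bP^1}\sY$, where $M$ maps to $\bP^1$ by $\kappa(c)$. It is smooth over $M$ with irreducible fibers, and hence irreducible. Define $\ev:H\to W$ by $\ev(C,f)=(C,f(c))$.

Let $\Sigma\subset M$ be the locus of chains $C_0\cup C_1\cup\cdots\cup C_{\ell}$ of the following shape. The component $C_0$ contains $a_1,a_2,a_3$ and meets $C_1$ at its point over $b$. For $i\ge1$, the component $C_i$ contains $p_i$ and $q_i$, and $C_{\ell}$ also contains $c$. Give $C_i$ the coordinate in which $p_i=0$, $q_i=\infty$, and the node with $C_{i-1}$ is $1$. Let $t_i$ be the coordinate of its fourth special point. This identifies $\Sigma$ with $(\Gm\setminus\{1\})^{\ell}$, and $W_{\Sigma}=\Sigma\times\sY_b$.

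Take a free chain $(\gamma_i,\tau_i)$ from $\sigma(b)$ to a point $y$. Choose any positive integers $N_i$ and any $t\in\Sigma$ with $t_i^{N_i}=\tau_i$ for all $i$. On the corresponding curve $C$, define $f$ to be $\sigma\circ\kappa$ on $C_0$ and $z\mapsto\gamma_i(z^{N_i})$ on $C_i$. These maps agree at the nodes, so $(C,f)\in\widetilde{H}$, and $f(c)=y$. The bundle $f^*\sT(-\kappa^*A)$ is trivial on the tree $C_1\cup\cdots\cup C_{\ell}$, which meets $C_0$ in one point. Hence
$$H^1(C,f^*\sT(-\kappa^*A))=H^1(\bP^1,\sigma^*\sT(-A))=0,$$
and $(t,y)\in\ev(H_{\Sigma})$ by Lemma \ref{th:unobstructed}. As the $N_i$ vary, the possible $t$ form a product of $\ell$ infinite sets, which is dense in $\Sigma$. So the closure of $\ev(H_{\Sigma})$ contains $\Sigma\times\{y\}$. By hypothesis the points $y$ are dense in $\sY_b$. Lemma \ref{th:leading} now shows that $\ev(H)$ is dense in $W$.

Finally, we fix the new contact points. Let $Q=(\bP^1)^{2\ell}$. Recording the points $\kappa(p_i)$ and $\kappa(q_i)$ gives a birational morphism $W\to Q\times\sY$. Each component $H_{\nu}$ of $H$ dominates $M$, so the locus where $C$ is smooth is dense in it. Let $Z_{\nu}\subset Q\times\sY$ be the image of this locus. The $Z_{\nu}$ are countably many irreducible constructible sets, each dominates $Q$, and their union is dense.

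Choose a countable algebraically closed field $k_0\subset\bC$ over which $\sY$ and all the $Z_{\nu}$ are defined. A very general point $S_1\in Q$ is generic over $k_0$. The closure in $\sY$ of the union of the fibers $(Z_{\nu})_{S_1}$ is stable under the automorphisms of $\bC$ over $k_0(S_1)$, so it is defined over $k_0(S_1)$. It therefore spreads out to a closed subset of $Q\times\sY$ containing the generic point of every $Z_{\nu}$. This subset must be all of $Q\times\sY$, so the union of the fibers is dense in $\sY$. Every point of that union lies on a section of $\pi$ which agrees with $\sigma$ on $A$ and, by equation \ref{eq:prescribed}, meets $\Delta$ only over $S_0\cup S_1$. This proves Proposition \ref{th:criterion}, and with it Theorems \ref{th:special} and \ref{th:moving}.\qed

\noindent{\bf Remark} The bound $\lambda\le n$ in Theorem \ref{th:moving} is the limit of this method. If a section $\sigma$ meets $\sD$ only at finitely many points, at which $\sD$ is smooth over $\bP^1$, then $\sigma^*\sT$ has rank $n$ and degree $-\lambda$. So $H^1(\bP^1,\sigma^*\sT)\neq0$ as soon as $\lambda>n$. We do not know whether integral points are potentially dense in that range.

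\end{document}
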